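\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,a4wide}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Remark}[Theorem]{Remark}
\numberwithin{equation}{section}

\newcommand\R{\mathbb{R}}
\newcommand\Q{\mathbb{Q}}
\newcommand\Z{\mathbb{Z}}
\newcommand\cH{\mathcal{H}}
\newcommand\cK{\mathcal{K}}
\newcommand\cL{\mathcal{L}}
\newcommand\eps{\varepsilon}
\newcommand\an[1]{\langle #1\rangle}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Div}{div}

\title[Open manifolds of positive intermediate Ricci curvature]{Positive intermediate Ricci curvature\\ on open manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

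\begin{document}

\begin{abstract}
Let $M^n$ be a complete non-compact manifold with $\Ric_k>0$. If the volumes of its unit balls are bounded away from zero, or if $k=n-2$, then each compact subset of $M$ lies in a handlebody whose handles have index less than $k$. In particular, a non-collapsed open manifold with $\Ric_2>0$ is covered by $\R^n$. The Busemann function is not assumed to be proper. The main tool is an angle comparison which holds near almost minimal sets of dimension at least $k$.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the extension of the Gromoll--Meyer theorem from sectional curvature to the intermediate Ricci curvatures. The results are stated in Section \ref{subsec:results}. Section \ref{subsec:background} describes what was known before, and which earlier ideas we use.

Throughout, $M$ is an \emph{open} manifold: a complete, connected, non-compact Riemannian manifold without boundary, of dimension $n\ge3$. We fix $1\le k\le n-1$ and a point $o\in M$, and write $\rho=d(o,\cdot)$, $B_r=\{\rho\le r\}$ and $\partial B_r=\{\rho=r\}$.

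\subsection{Main results}\label{subsec:results}

One says that $\Ric_k>0$ if $\sum_{i=1}^k\sec(v,e_i)>0$ for all orthonormal vectors $v,e_1,\dots,e_k$, and similarly for $\Ric_k\ge0$. The case $k=1$ is sectional curvature and the case $k=n-1$ is Ricci curvature. The condition becomes weaker as $k$ increases.

An open manifold of positive sectional curvature is diffeomorphic to $\R^n$ \cite{GM}. The corresponding problem for $\Ric_k>0$ is to show that $M$ has no topology in degrees $k$ and above. Shen \cite{Sh1} proved this when the Busemann function
\[ b(x)=\lim_{R\to\infty}\bigl(R-d(x,\partial B_R)\bigr) \]
is proper, meaning that its sublevel sets are compact. Properness is now known to fail for some metrics with $\Ric_2>0$. Our first theorem solves the problem for all non-collapsed manifolds, that is, those with
\[ \inf_{x\in M}\vol B(x,1)>0. \]
By an \emph{$m$-handlebody} we mean a compact smooth domain, possibly disconnected, built from handles of index at most $m$.

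\medskip
\noindent{\bf Theorem A.} {\it Let $M$ be a non-collapsed open manifold with $\Ric_k\ge0$, and with $\Ric_k>0$ outside a compact set. Then every compact subset of $M$ lies in the interior of a $(k-1)$-handlebody. In particular $H_j(M;G)=0$ for all $j\ge k$ and all abelian groups $G$.}
\medskip

No bound on the sectional curvature, injectivity radius or volume growth is required. For $k=2$ we obtain the following.

\medskip
\noindent{\bf Theorem B.} {\it The universal cover of a non-collapsed open $n$-manifold with $\Ric_2>0$ is diffeomorphic to $\R^n$, and the fundamental group is isomorphic to a subgroup of $\Q$.}
\medskip

Call a compact set \emph{obstructed} if it lies in the interior of no $(k-1)$-handlebody. Theorem A comes from a statement about non-negative curvature: an obstructed set forces the Busemann function to be proper.

\medskip
\noindent{\bf Theorem A$'$.} {\it Let $M$ be a non-collapsed open manifold with $\Ric_k\ge0$ which contains an obstructed set. Then $b(x)/\rho(x)\to1$ as $x\to\infty$, and $\pi_1(M)$ is finitely generated.}
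\medskip

The same method gives two results in which collapse is allowed.

\medskip
\noindent{\bf Theorem C.} {\it The conclusions of Theorem A$\,'$ hold for every open manifold with $\Ric_k\ge0$ which contains a closed minimal submanifold of dimension at least $k$.}

\medskip
\noindent{\bf Theorem D.} {\it For $k=n-2$, Theorem A holds without the non-collapsing hypothesis. Thus every open $n$-manifold with $\Ric_{n-2}>0$ has $H_{n-2}(M;G)=0$.}
\medskip

We do not settle the problem for collapsed manifolds with $2\le k\le n-3$, and we do not show that the group in Theorem B is trivial.

Here is the strategy. If $b/\rho$ does not tend to $1$, then at arbitrarily large scales there are points which are far from lying on any long segment from $o$. In non-negative sectional curvature, Toponogov's theorem would separate the directions to these points by a definite angle, which is impossible. Toponogov's theorem is not available for $\Ric_k\ge0$. We prove a substitute for it at the points of an almost minimal $k$-dimensional set (Proposition \ref{prop:angle}). Such sets are found by minimising a weighted volume among obstructed sets (Proposition \ref{prop:existence}).

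Each of these sets is almost minimal only over a limited range of scales, while the points in question may occur very sparsely. The angles must therefore be carried across arbitrarily long gaps with almost no loss (Proposition \ref{prop:persist}). Inside a gap, the points already chosen provide a barrier. We exploit it by a Morse-theoretic argument involving two functions (Proposition \ref{prop:sweep}).

Section \ref{sec:concave} contains the Morse theory, Section \ref{sec:angles} the comparison results, and Section \ref{sec:minimise} the variational problem. The theorems are proved in Section \ref{sec:proofs}.

\subsection{Geometric background}\label{subsec:background}

The link between $\Ric_k$ and handle decompositions goes back to Wu's work on partially convex functions \cite{Wu}, on which Shen's theorem is based. Properness of $b$ follows from suitable conditions at infinity, such as Euclidean volume growth \cite{Sh2}. Pan and Wei \cite{PW} showed that it can fail when $\Ric>0$, and Xue has given examples with $\Ric_2>0$ on $\R^n$; see \cite[\S1.4]{CM}.

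For $k=n-1$ the homological problem can be solved without properness. If $\Ric>0$ then $H_{n-1}$ vanishes, by Yau \cite{Ya} over $\R$ and by Shen and Sormani \cite{SS} over $\Z$. In dimension three, Schoen and Yau \cite{SY} proved that $M$ is diffeomorphic to $\R^3$. The same conclusion is expected in all dimensions under the condition PIC1, which implies $\Ric_2>0$; see \cite{To} for a survey.

Two recent papers treat smaller $k$. Reiser and Zarei \cite{RZ} prove vanishing theorems for homology under volume hypotheses, which for open manifolds include the case of Euclidean volume growth. The closest work to ours is that of Chen and Ma \cite{CM} on $k=2$. They show that $\Ric_2\ge0$ and $\limsup R^{2-n}\vol B_R=\infty$ imply that the universal cover is $\R^n$. For $\Ric_2>0$ and $n=4$ they remove the growth condition. Non-collapsing is a condition of a different kind, which is compatible with linear volume growth. Theorem D extends the handlebody statement behind their four-dimensional result to all dimensions.

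We take from \cite{CM} the idea of minimising over obstructed sets, although our functional is different. The second variation computation leading to \eqref{eq:laplace} is also theirs when $k=2$. Two of their results are used as stated, the first for Theorem D and the second for Theorem B.

\begin{Theorem}[{\cite[Theorem 1.10 and Proposition 3.3]{CM}}]\label{thm:CM}
\leavevmode
\begin{enumerate}
\item If $M$ is open with $\Ric\ge0$ and $\vol B_R=O(R^2)$, then $b/\rho\to1$ at infinity.
\item A simply connected open manifold of dimension $n\ge4$, each compact subset of which lies in the interior of a $1$-handlebody, is diffeomorphic to $\R^n$.
\end{enumerate}
\end{Theorem}

Counting directions at widely separated scales is Gromov's device \cite{Gr1}. Submanifolds of dimension at least $k$ are known to be rigid under $\Ric_k$ bounds; see Guijarro and Wilhelm \cite{GuW}. Our stationary sets are a version of White's $(m,h)$ sets \cite{Wh}. The density bound in Section \ref{sec:minimise} is the standard one for the Plateau problem, in the form used in \cite{DDG}.

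\section{Partially concave functions}\label{sec:concave}

From now on $\Ric_k\ge0$. Distance functions then have a controlled Hessian on $k$-planes tangent to their level sets. This property is not preserved by sums. In Section \ref{subsec:support} we make the property precise, and in Section \ref{subsec:sweep} we show how to use two such functions together without adding them.

\subsection{Support functions}\label{subsec:support}

An \emph{upper support} for $f$ at $x$ is a $C^2$ function which is $\ge f$ near $x$ and equals $f$ at $x$. We write $\tr_P$ for the trace of a quadratic form on a subspace $P$, and $\nabla^Pf$ for the projection of $\nabla f$ to $P$. For a unit vector $v$ put $R_v(\xi)=\an{R(\xi,v)v,\xi}$.

Let $\gamma\colon[0,t]\to M$ be a unit speed geodesic with velocity $v$. We always identify the tangent spaces along $\gamma$ by parallel transport. If $X$ is a field along $\gamma$ depending linearly on a vector $\xi$, then the length of $s\mapsto\exp_{\gamma(s)}X(s)$ is smooth near $\xi=0$, and equals
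\begin{equation}\label{eq:variation}
t+\an{X(t)-X(0),v}+\frac12\int_0^t\bigl(|(X')^\perp|^2-R_v(X)\bigr)\,ds+o(|\xi|^2).
\end{equation}

\begin{Lemma}\label{lem:distance}
Let $D=d(q,y)>0$, and let $\nu$ be the velocity at $y$ of a minimal geodesic from $q$. Then $d(q,\cdot)$ has an upper support at $y$ with gradient $\nu$, whose Hessian $H$ satisfies $H(\nu,\cdot)=0$ and has the following property. If $e_1,\dots,e_m$ are unit vectors, and for some $a>0$
\[ \sum_i\an{e_i,\xi}^2\le a|\xi|^2\ \text{ for all }\xi,\qquad m-\sum_i\an{e_i,\nu}^2\ge ak, \]
then $\sum_iH(e_i,e_i)\le m/D$. This applies in particular to an orthonormal basis of any $(k+1)$-plane, or of any $k$-plane orthogonal to $\nu$.
\end{Lemma}

\begin{proof}
Take $X=(s/D)\xi$ in \eqref{eq:variation}. Then $H(\xi,\xi)=|\xi^\perp|^2/D-Q(\xi^\perp)$, where $Q=\int(s/D)^2R_\nu\,ds$ has non-negative trace on every $k$-plane in $\nu^\perp$. The operator $T=a^{-1}\sum e_i^\perp\otimes e_i^\perp$ on $\nu^\perp$ satisfies $0\le T\le1$ and $\tr T\ge k$. Hence $kT/\tr T$ is a convex combination of orthogonal projections of rank $k$, and $\tr(QT)\ge0$.
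\end{proof}

\begin{Definition}
We write $\cL f\le c$ at $x$ if $f$ has an upper support at $x$ with gradient $\lambda v$, where $|v|=1$ and $\lambda\ge1$, and with Hessian $H$ satisfying
\[ H(v,v)\le0,\qquad H(v,v^\perp)=0,\qquad \tr_PH\le c\ \text{ for all $k$-planes }P\perp v. \]
\end{Definition}

This property passes to the minimum of finitely many functions. By Lemma \ref{lem:distance}, $\cL d(q,\cdot)\le k/d(q,\cdot)$ away from $q$.

\begin{Lemma}\label{lem:smooth}
Suppose that $f$ is locally semiconcave and $\cL f\le c$ near a compact set $C$. Then there is an $A>0$ such that for each $\eta>0$ there is a smooth function $\hat f$ near $C$ with $|\hat f-f|<\eta$ and
\[ \tr_P\Hess\hat f\le c+\eta+A|\nabla^P\hat f|^2 \]
for all $k$-planes $P$ at points of $C$.
\end{Lemma}

\begin{proof}
At almost every point near $C$ the function $f$ is twice differentiable, with $\Hess f\le C_1$ for a fixed $C_1>0$. At such a point we also have $\nabla f=\lambda v$ and $\Hess f\le H$. A $k$-plane $P$ has an orthonormal basis $e_1=e\cos\alpha+v\sin\alpha,\ e_2,\dots,e_k$, where $e,e_2,\dots,e_k$ are orthonormal in $v^\perp$. We have
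\[ \Hess f(e_1,e_1)\le H(e,e)\cos^2\alpha,\qquad \Hess f(e_i,e_i)\le H(e_i,e_i)\cos^2\alpha+C_1\sin^2\alpha\quad(i\ge2). \]
As $\sin^2\alpha\le|\nabla^Pf|^2$, this gives $\tr_P\Hess f\le c+A|\nabla^Pf|^2$ with $A=|c|+kC_1$.

So the semiconcave function $F=-e^{-Af}$ satisfies $\tr_P\Hess F\le cA|F|$ almost everywhere, for all $P$. The Riemannian convolutions $\hat F$ of $F$ satisfy the same inequality up to an error tending to zero; compare \cite{GW,Wu}. Indeed, $\hat F$ is locally an average of compositions of $F$ with maps $C^2$-close to the identity, $\Hess F$ is bounded above as a distribution, and the sum of the $k$ largest eigenvalues is a convex monotone function of a symmetric matrix. Now put $\hat f=-A^{-1}\log(-\hat F)$.
\end{proof}

\subsection{Sweeping with two functions}\label{subsec:sweep}

The family of obstructed sets is closed under ambient isotopies, Hausdorff limits, and passing to larger compact sets. The union of an unobstructed set and an embedded disc of dimension less than $k$ is unobstructed. To see this, make the boundary of an enclosing handlebody transverse to the disc, triangulate the part of the disc which lies outside, and thicken its simplices to handles.

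\begin{Proposition}\label{prop:sweep}
Let $w$ and $\beta$ be locally semiconcave near $B_R$, with $\cL w\le-c$ and $\cL\beta\le\delta$ there. Suppose that $\Lambda>0$ and $0\le\Lambda\delta<c$. Then every obstructed set $K\subset B_R$ satisfies
\[ \min_K\beta-\max_{\partial B_R}\beta\ \le\ \Lambda^{-1}\Bigl(\max_{B_R}w-\min_{B_R}w\Bigr). \]
\end{Proposition}

\begin{proof}
Suppose the inequality fails. By Lemma \ref{lem:smooth}, after changing $c$ and $\delta$ slightly we may assume that $w$ and $\beta$ are smooth, and that for all $k$-planes $P$
\[ \tr_P\Hess w\le-c+A|\nabla^Pw|^2,\qquad \tr_P\Hess\beta\le\delta+A|\nabla^P\beta|^2. \]
After adding constants, there is an $\ell>0$ with $\beta>\ell$ on $K$, $\beta<0$ on $\partial B_R$, and $0<w<\Lambda\ell$ on $B_R$. For $0\le s\le\ell$ put
\[ F(x,s)=w(x)-\Lambda(\ell-s)-e^{\Gamma(s-\beta(x))},\qquad U_s=\{x\in B_R: F(x,s)\ge0\}. \]
Then $U_0$ is empty. Choose $\Gamma\ge A(\Lambda+1)$ so large that $F(\cdot,\ell)>0$ on $K$ and no $U_s$ meets $\partial B_R$.

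Let $\lambda=\Gamma e^{\Gamma(s-\beta)}$, so that $\partial_sF=\Lambda-\lambda$. At a point where $\nabla_xF=0$ and $\partial_sF\ge0$ we have $\nabla w=-\lambda\nabla\beta$ and $\lambda\le\Lambda$. Therefore
\[ \tr_P\Hess_xF\le-c+\lambda\delta+\lambda(A\lambda+A-\Gamma)|\nabla^P\beta|^2<0 \]
for all $k$-planes $P$. So at such points $\Hess_xF$ has fewer than $k$ non-negative eigenvalues.

By compactness, all these properties survive a $C^2$-small perturbation of $F$. We may thus assume that $\{F=0\}$ is a regular hypersurface on which $s$ is a Morse function, with distinct critical values in $(0,\ell)$. Between critical values, $U_s$ moves by an ambient isotopy. As $s$ increases through a critical value, $U_s$ loses a handle if $\partial_sF<0$ at the critical point, and gains one if $\partial_sF>0$. The index of a handle which is gained is the number of positive eigenvalues of $\Hess_xF$, so it is less than $k$. None of these changes turns an unobstructed set into an obstructed one. Hence $U_\ell$ is unobstructed, although it contains $K$.
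\end{proof}

As a first application we recover the form of Shen's theorem that we need.

\begin{Corollary}[cf.~\cite{Sh1}]\label{cor:Shen}
If $\Ric_k>0$ outside a compact set and $b$ is proper, then $M$ contains no obstructed set.
\end{Corollary}

\begin{proof}
The function $-b$ is $1$-Lipschitz and locally semiconcave. From each point $x$ there is a ray $\gamma$ with $b(\gamma(s))=b(x)+s$. Thus $-b\le d(\gamma(t),\cdot)-b(\gamma(t))$, with equality at $x$. Given $R$, there are $s_0,c>0$ such that $\int_0^{s_0}\tr_PR_v\,ds\ge2c$ for every ray starting in $B_{R+1}$ and every $k$-plane $P\perp v$. In \eqref{eq:variation} let $X$ equal $\xi$ on $[0,s_0]$ and decrease linearly to zero at $t=s_0+k/c$. This gives $\cL(-b)\le-c$ on $B_{R+1}$.

Apply Proposition \ref{prop:sweep} with $w=\beta=-b$ and $\delta=0$, and let $\Lambda\to\infty$. If $K$ is obstructed, we obtain $\min_{\partial B_R}b\le\max_Kb$ for all large $R$. So $b$ is not proper.
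\end{proof}

\section{Angles near stationary sets}\label{sec:angles}

In this section we introduce a coarse angle between two distant points, as seen from $o$ at a given scale. Section \ref{subsec:angle} gives a lower bound for it. Section \ref{subsec:persist} shows that it hardly decreases when the scale is reduced.

\subsection{Separation and stationary sets}

For $q\in M$ let $h_q=d(q,\cdot)-d(q,o)$. The \emph{separation} of $q$ and $q'$ at scale $t$ is
\[ \sigma_t(q,q')=2+\frac1t\min_{B_t}(h_q+h_{q'})\ \ge0. \]
In Euclidean space, distant points seen at an angle $\alpha$ have separation close to $2-2\cos(\alpha/2)$.

\begin{Lemma}\label{lem:packing}
If $\rho(q_a)\ge t$ for $a=1,\dots,N$, and $\sigma_t(q_a,q_{a'})\ge\theta>0$ whenever $a\ne a'$, then $N\le N(n,\theta)$.
\end{Lemma}

\begin{proof}
Let $y_a\in\partial B_t$ lie on a segment from $o$ to $q_a$. Then $h_{q_a}(y_a)=-t$, while $h_{q_a}(y_{a'})\ge-t+\theta t$ for $a'\neq a$. So $d(y_a,y_{a'})\ge\theta t$, and the Bishop--Gromov inequality applies.
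\end{proof}

\begin{Definition}
A set $S$ is \emph{$(j,h)$-stationary at $x\in S$} if, for every $C^2$ function $f$ such that $f|_S$ has a local minimum at $x$, there is a $j$-plane $P\subset\ker df_x$ with
\[ \tr_P\Hess f\ge-h|\nabla f(x)|. \]
An \emph{$h$-stationary set} is a non-empty compact set which is $(k,h)$-stationary at each of its points.
\end{Definition}

For $j\ge k$, averaging over the $k$-planes in $P$ shows that $(j,h)$-stationary implies $(k,h)$-stationary. A closed minimal submanifold of dimension at least $k$ is $0$-stationary, as one sees by taking $P$ to be its tangent space.

\subsection{A lower bound for the separation}\label{subsec:angle}

The next result is our substitute for Toponogov's theorem.

\begin{Proposition}\label{prop:angle}
For $0<\delta\le\frac12$ there are $\theta,\eps\in(0,1)$, depending only on $n$ and $\delta$, with the following property. Suppose that
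\[ \rho(z)=t,\qquad \rho(q)\ge2t,\qquad h_q(z)\ge-(1-\delta)t, \]
and that $B_r$ contains an $(\eps/t)$-stationary set $S$, where $r\le\eps t$. Then
\[ \sigma_s(q,z)\ge\theta-5r/s\qquad\text{for }0<s\le t/2. \]
\end{Proposition}

\begin{proof}
Rescale so that $t=1$. Put $h_1=h_q$, $h_2=h_z$, $T=1-\delta/4$ and $C_0=5n/\delta$. Choose, in this order,
\[ A>240n^2(3C_0+3),\qquad \theta=\delta e^{-A}/100,\qquad \eps=\theta/(10A), \]
and let $\psi(d)=\theta e^{Ad}/A$. Thus $\psi''=A\psi'$, and $\theta\le\psi'\le\delta/100$ on $[0,1]$. Fix a smooth concave function $\Psi$ with $\frac12\le\Psi'\le\frac32$ and $\Psi(u)=u-u^2/40$ for $|u|\le3$. The function
\[ \Phi(E_1,E_2,\psi)=\psi\bigl(\Psi(E_1/\psi)+\Psi(E_2/\psi)-1\bigr) \]
is jointly concave for $\psi>0$. We evaluate it at
\[ d=d(x,y),\qquad E_i=h_i(y)+d,\qquad \psi=\psi(d), \]
and minimise over all $x\in S$ and $y\in M$ with $d\le T$. The resulting expression is increasing in $h_1(y)$, $h_2(y)$ and $d$. So a minimum remains a local minimum when these are replaced by upper supports.

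Let $(x,y)$ be a minimiser. We claim that $d=0$. Pairs with $d=0$ satisfy $|\Phi+\psi(0)|\le3r$, so the minimum is negative. Since $E_i\ge h_i(x)\ge-r$, it follows that the numbers $u_i=E_i/\psi$ lie in $(-3,3)$. If $d=T$, then
\[ h_1(z)\le h_1(y)+d(y,z)=E_1+E_2+1-2T\le6\psi(1)-1+\delta/2<-1+\delta, \]
contrary to the hypothesis.

Suppose then that $0<d<T$, and let $v$ be the velocity of a segment from $x$ to $y$. Both $q$ and $z$ are at distance at least $\delta/5$ from $y$. Let $\nu_i$ and $H_i$ be the gradient and Hessian of the support for $h_i$ given by Lemma \ref{lem:distance}. Put
\[ a_i=\Psi'(u_i)\in[\tfrac12,\tfrac32],\qquad p=-\psi'\,\frac{\partial\Phi}{\partial\psi}=\psi'\Bigl(1-\frac{u_1^2+u_2^2}{40}\Bigr)\in[\tfrac12\psi',\psi']. \]

First we vary $y$. The first variation gives
\[ a_1(\nu_1+v)+a_2(\nu_2+v)=pv. \]
Hence there is a unit vector $e\perp v$ with $\nu_i=-c_iv+s_ie$ for $i=1,2$, and $\sum a_i(1-c_i)=p$. As $p\le1/100$, we find that
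\begin{equation}\label{eq:small}
s_i^2\le4p,\qquad s_1^2+s_2^2\ge\tfrac23p,\qquad \lambda_i:=s_i^2/c_i^2\le8p.
\end{equation}
Since $H_i(\nu_i,\cdot)=0$, we have $H_i(v,v)=\lambda_iH_i(e,e)$. Moving $y$ along the geodesic, and using the concavity of $\Phi$, the second variation gives
\begin{equation}\label{eq:second}
\sum_ia_i\lambda_iH_i(e,e)\ge Ap.
\end{equation}

Next we move $x$ and $y$ together, taking $X\equiv\xi$ in \eqref{eq:variation}. This produces a smooth function of $\exp_x\xi$ whose restriction to $S$ has a local minimum at $x$. Its gradient is $-(a_1+a_2-p)v$, and its Hessian on vectors $\xi\perp v$ is
\[ \sum_ia_iH_i(\xi,\xi)-\frac{s_1^2+s_2^2}{20\psi}\an{\xi,e}^2-(a_1+a_2-p)\int_0^dR_v(\xi). \]
By \eqref{eq:small}, $(s_1^2+s_2^2)/(20\psi)\ge A/60$. Stationarity now provides a $k$-plane $P\perp v$ with
\begin{equation}\label{eq:stationary}
-3\eps\le\sum_ia_i\tr_PH_i-\frac{A\tau^2}{60},
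\end{equation}
where $\tau$ is the length of the projection of $e$ to $P$. Lemma \ref{lem:distance}, applied to $P\oplus\R v$, gives
\begin{equation}\label{eq:plane}
\tr_PH_i+\lambda_iH_i(e,e)\le C_0.
\end{equation}
By \eqref{eq:second} and \eqref{eq:plane}, $\sum a_i\tr_PH_i\le3C_0$. So \eqref{eq:stationary} and the choice of $A$ force $\tau<1/(2k)$.

We can therefore apply Lemma \ref{lem:distance} to an orthonormal basis of $P$ together with $e$, taking $a=1+\tau$. The hypothesis holds because $k+1-2s_i^2\ge k+\frac12\ge ak$. We obtain
\[ \tr_PH_i+H_i(e,e)\le C_0. \]
By taking convex combinations, \eqref{eq:plane} remains true with $\lambda_i$ replaced by any number in $[\lambda_i,1]$. We use $\lambda_i/(8p)$. Then \eqref{eq:second} gives $\sum a_i\tr_PH_i\le3C_0-A/8$, which contradicts \eqref{eq:stationary}. This proves the claim.

The minimum is thus at least $-\psi(0)-3r$. Since $\Psi(u)\le u$, for all $x\in S$ and $y\in B_{1/2}$ we have
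\[ h_1(y)+h_2(y)+2d\ge\psi(d)-\psi(0)-3r\ge\theta d-3r. \]
As $d\le\rho(y)+r$, this gives $h_1+h_2\ge-(2-\theta)\rho-5r$ on $B_{1/2}$.
\end{proof}

\subsection{Passing to smaller scales}\label{subsec:persist}

In the second alternative below no stationary set is needed, and $r/t$ may be arbitrarily small.

\begin{Proposition}\label{prop:persist}
For $0<\kappa<1$ there is an $\eps=\eps(n,\kappa)>0$ with the following property. Let $0<r\le\eps t$, let $\rho(q),\rho(q')\ge t/\eps$, and suppose that $\sigma_t(q,q')\ge\sigma$ with $0\le\sigma\le1$. Assume one of the following.
\begin{enumerate}
\item $B_r$ contains an $(\eps/t)$-stationary set.
\item $B_{r/4}$ is obstructed, and there are finitely many points $q_a$ with $\rho(q_a)\ge t/\eps$ such that $\beta=\min_ah_{q_a}$ satisfies $\beta\le-r/2$ on $\partial B_r$.
\end{enumerate}
Then $\sigma_s(q,q')\ge\sigma-\kappa-10r/s$ for $0<s\le t/2$.
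\end{Proposition}

\begin{proof}
Take $\eps=\kappa/(400n)$, and rescale so that $t=1$. Put
\[ g=h_q+h_{q'},\qquad \varphi(d)=(2-\sigma+\kappa)d-\kappa d^2/4, \]
so that $1\le\varphi'\le3$ on $[0,1]$. For $x\in B_{2r}$ define
\[ w(x)=\min_{d(x,y)\le1}\bigl(g(y)+\varphi(d(x,y))\bigr). \]
If $w(x)=g(x)$ for some such $x$, then $g\ge-(2-\sigma+\kappa)\rho-10r$ on $B_{1/2}$, and we are done. So we assume that $w<g$ on $B_{2r}$ and seek a contradiction.

If $d(x,y)=1$, then $g(y)+\varphi(1)\ge3\kappa/4-4r>4r\ge g(x)$. So every minimiser $y$ has $0<d<1$, where $d=d(x,y)$. It follows that $w$ is locally $3$-Lipschitz. It is also locally semiconcave: in a local orthonormal frame it is the minimum, over $|\xi|\le1$, of the uniformly semiconcave functions $x\mapsto g(\exp_x\xi)+\varphi(|\xi|)$.

Let $v$ be the velocity of a segment from $x$ to a minimiser $y$. By Lemma \ref{lem:distance}, $g$ has an upper support at $y$ whose Hessian $H$ has trace at most $\kappa/4$ on every $(k+1)$-plane. Minimality in $y$ shows that its gradient is $-\varphi'v$, and that $H(v,v)\ge-\varphi''=\kappa/2$. Hence $\tr_PH\le-\kappa/4$ for all $k$-planes $P\perp v$.

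Now move $x$ to $\exp_x\xi$ and $y$ to $\exp_y\xi^\perp$, using $X(s)=\xi^\perp+(1-s/d)\an{\xi,v}v$ in \eqref{eq:variation}. We obtain an upper support for $w$ at $x$ with gradient $-\varphi'v$ and Hessian
\[ -\frac\kappa2\an{\xi,v}^2+H(\xi^\perp,\xi^\perp)-\varphi'\int_0^dR_v(\xi^\perp). \]
Thus $\cL w\le-\kappa/4$ near $B_r$.

In case (1), take $x$ to be a point where $w$ attains its minimum on the stationary set. This gives $-\kappa/4\ge-3\eps$, which is false. In case (2) we have $\cL\beta\le2k\eps$ near $B_r$. Proposition \ref{prop:sweep}, with $K=B_{r/4}$ and $\Lambda=25$, then gives $r/4\le6r/25$, which is also false.
\end{proof}

\section{Obstructed sets of least volume}\label{sec:minimise}

This section supplies the stationary sets. Our goal is the following result, whose first part is due to Chen and Ma when $k=2$ \cite[Theorem 1.4]{CM}.

\begin{Proposition}\label{prop:existence}
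Suppose that $M$ contains an obstructed set.
\begin{enumerate}
\item $\vol B_R=O(R^{n-k})$ as $R\to\infty$.
\item If $M$ is non-collapsed and $0<\eps<1$, then for all sufficiently large $R$ the ball $B_{\eps R}$ contains an $(\eps/R)$-stationary set.
\end{enumerate}
\end{Proposition}

\subsection{The variational problem}

A \emph{$j$-set} is the image in $M$ of a finite $j$-dimensional simplicial complex under a Lipschitz map. Fix a smooth triangulation of $M$. Some finite subcomplex is obstructed, so there is a least $j$ for which obstructed $j$-sets exist. Let $\cK$ be the family of these sets, and put $m_0=\inf_{K\in\cK}\cH^j(K)$, where $\cH^j$ is Hausdorff measure.

We use the Federer--Fleming construction \cite{FF}, which projects a compact set radially, one cell at a time, from interior points outside the set. Each such projection is a limit of ambient isotopies, so it takes obstructed sets to obstructed sets; compare the deformation theorem in \cite[\S2]{DDG}. We need two standard consequences.
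\begin{itemize}
\item[(D1)] A compact subset of a given bounded region, with sufficiently small $\cH^i$-measure, can be projected into a finite subcomplex of dimension less than $i$.
\item[(D2)] There are $c_1,C_1>0$, depending only on $n$, with the following property. Let $Q_s\subset\R^n$ denote concentric closed cubes of side $s$. If $0<\eta\le s/8$ and $K$ is compact with $\cH^j(K\cap Q_s)\le c_1\eta^j$, then there is a Lipschitz composition $\Pi$ of such projections, equal to the identity outside $Q_s$, with
\[ \cH^j\bigl(\Pi(K\cap Q_s)\bigr)\le C_1\cH^j\bigl(K\cap Q_s\setminus Q_{s-4\eta}\bigr). \]
\end{itemize}
In (D2) one uses a grid of mesh between $\eta$ and $2\eta$. The part of $K$ in the inner cubes is too small to cover a $j$-face, and so it ends in the $(j-1)$-skeleton.

By (D1) we have $j\ge k$. By (D1) and the minimality of $j$, the members of $\cK$ in any given bounded region have $\cH^j$-measure bounded away from zero.

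\begin{Lemma}\label{lem:minimiser}
Let $\lambda>0$. Let $\chi\colon M\to[0,1]$ and $\phi_0\colon M\to[0,\infty)$ be smooth, with $\chi$ compactly supported, $|\nabla\chi|\le2/\lambda$ and $|\nabla\phi_0|\le1/\lambda$. Suppose that $\Omega=\{\chi>0\}$ contains a member of $\cK$, and put
\[ \phi=\phi_0-j\log\chi,\qquad m=\inf\Bigl\{\int_Ke^\phi\,d\cH^j: K\in\cK,\ K\subset\Omega\Bigr\}. \]
Then there is a non-zero measure $\mu$ on $\Omega$, with support $S\subset\Omega$, such that
\begin{enumerate}
\item $\int e^\phi\,d\mu\le m$ and $\mu(\Omega)\ge m_0$;
\item $S$ is $(j,|\nabla\phi(x)|)$-stationary at each $x\in S$;
\item $\int_{B(x,\lambda)\cap\Omega}e^\phi\,d\mu\ge c(n)\lambda^{j-n}\vol B(x,\lambda)$ for each $x\in S$, where $c(n)>0$.
\end{enumerate}
\end{Lemma}

\begin{proof}[Proof of Proposition \ref{prop:existence} assuming Lemma \ref{lem:minimiser}]
(1) Fix $K\in\cK$ and let $B_R\supset K$. Take $\lambda=R$, $\phi_0=0$, and $\chi$ equal to $1$ on $B_R$ and supported in $B_{2R}$. Then $m\le\cH^j(K)$. For $x\in S$ we have $\vol B(x,R)\ge3^{-n}\vol B_R$. Parts (1) and (3) of the lemma give $\vol B_R=O(R^{n-j})$, and $j\ge k$.

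(2) Take $\lambda=1$. By non-collapsing, the right-hand side in part (3) of the lemma is at least a constant $c_2>0$ depending only on $M$. Put $\alpha=\eps^2/6$, and choose $K\in\cK$ with
\[ \cH^j(K)-m_0<(1-e^{-\alpha})c_2. \]
Let $r=\eps R/3$, with $R$ so large that $r\ge2$ and $K\subset B_r$. Choose $\chi$ equal to $1$ on $B_{4r}$. Choose $\phi_0$ equal to $0$ on $B_r$ and to $\alpha$ outside $B_{2r}$, with $|\nabla\phi_0|\le2\alpha/r=\eps/R$. By part (1) of the lemma,
\[ \int(e^\phi-1)\,d\mu<(1-e^{-\alpha})c_2. \]
Outside $B_{2r}$ we have $e^\phi-1\ge(1-e^{-\alpha})e^\phi$. So part (3) shows that $S\subset B_{2r+1}\subset B_{\eps R}$. In particular $S$ is compact, and by part (2) it is $(\eps/R)$-stationary.
\end{proof}

\subsection{The limit of a minimising sequence}

\begin{proof}[Proof of Lemma \ref{lem:minimiser}]
(1) Let $K_l$ be a minimising sequence. After passing to a subsequence, the associated varifolds converge in $\Omega$ to a $j$-varifold $V$. Let $\mu$ be its weight measure. Then $\int e^\phi d\mu\le m$. Since $\phi\to\infty$ at $\partial\Omega$, no unweighted mass is lost, and $\mu(\Omega)=\lim\cH^j(K_l)$. This limit is at least $m_0$, and it is positive because $\Omega$ is bounded.

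(2) The family $\cK$ is invariant under the flow of any vector field $X$ with compact support in $\Omega$. Hence $V$ is stationary for the weighted volume:
\[ \int e^\phi\bigl(\Div_PX+\an{\nabla\phi,X}\bigr)\,dV(x,P)=0. \]
Replacing $X$ by $e^{-\phi}X$, we obtain
\begin{equation}\label{eq:first}
\int\Div_PX\,dV\ge-\int|\nabla\phi|\,|X|\,d\mu.
\end{equation}
We now argue as in \cite{Wh}. Let $f|_S$ have a local minimum at $x$, and suppose that $\tr_P\Hess f<-|\nabla\phi||\nabla f|$ at $x$ for \emph{all} $j$-planes $P$. After adding a small multiple of $d(x,\cdot)^2$, the minimum is strict and this inequality holds near $x$. Let $\zeta\ge0$ be smooth and non-increasing, positive at $f(x)$, and zero from slightly above $f(x)$ onwards. Near $x$ put $X=\zeta(f)\nabla f$. Since the minimum is strict, $X$ can be cut off away from $S$ to a compactly supported field. This field violates \eqref{eq:first}.

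So some $j$-plane satisfies $\tr_P\Hess f\ge-|\nabla\phi||\nabla f|$ at $x$. Apply this to $f-\Lambda(f-f(x))^2$ and let $\Lambda\to\infty$. A limit of the resulting planes lies in $\ker df_x$ and satisfies the required inequality.

(3) We begin with a density bound: for $x$ in a given compact subset of $S$ and all sufficiently small $s$,
\begin{equation}\label{eq:density}
\mu(B(x,s))\ge c(n)s^j.
\end{equation}
Work in a $2$-bi-Lipschitz chart inside $\Omega$ on which $e^\phi$ varies by a factor at most $2$, with cubes $Q_s$ centred at $x$. This only changes the constants in (D2) by dimensional factors. If $\mu(Q_s)<c_1\eta^j$ and $\eta\le s/8$, we may compare $K_l$ with $\Pi(K_l)\in\cK$ for large $l$. This gives
\[ \cH^j(K_l\cap Q_s)\le C(n)\cH^j(K_l\cap Q_s\setminus Q_{s-4\eta})+o(1). \]
Hence $\mu(Q_{s-5\eta})\le a\,\mu(Q_s)$ for some $a=a(n)<1$. Iterate this with $\eta_i=(2a^i\mu(Q_s)/c_1)^{1/j}$. If $\mu(Q_s)/s^j$ were smaller than a dimensional constant, we would have $\sum5\eta_i\le s/4$, and so $\mu(Q_{s/2})=0$. This is impossible as $x\in S$, and \eqref{eq:density} follows.

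Fix $x\in S$ and put $r=\lambda\chi(x)/(16n)$. On the closed ball of radius $4r$ about $x$ we have $\chi(x)/2\le\chi\le2\chi(x)$ and $|\nabla\phi|\le1/r$. Write $d_x$ and $d_S$ for the distances from $x$ and $S$, and let $u=d_S^2/2$. We claim that
\begin{equation}\label{eq:laplace}
\Delta u\le n-j+d_S/r\qquad\text{on }\{d_x+d_S<4r\}
\end{equation}
in the sense of distributions. As $u$ is locally semiconcave, it suffices to check this almost everywhere. The Hessian of $u$ vanishes almost everywhere on $S$.

So let $u$ be twice differentiable at $y\notin S$, and put $d=d_S(y)$. Take a segment with velocity $v$ from a nearest point $x'\in S\cap B(x,4r)$ to $y$. If $\exp_{x'}\xi\in S$, then \eqref{eq:variation} with $X\equiv\xi$ bounds $u(\exp_y\xi)$ from above, and gives
\[ d\an{v,\xi}+\frac12\Hess u(\xi,\xi)+\frac d2\int_0^dR_v(\xi)\,ds\le o(|\xi|^2). \]
For any $\eta>0$, the difference between $\eta|\xi|^2$ and the left-hand side therefore has a local minimum on $S$ at $x'$. By part (2), letting $\eta\to0$, there is a $j$-plane $P\perp v$ with
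\[ \tr_P\Hess u\le\frac dr-d\int_0^d\tr_PR_v\,ds. \]
For unit vectors $e\perp P$, the field $X=(s/d)e$ gives $\Hess u(e,e)\le1-d\int_0^d(s/d)^2R_v(e)\,ds$. Adding these inequalities,
\[ \Delta u\le n-j+\frac dr-d\int_0^d\Bigl[\Bigl(1-\frac{s^2}{d^2}\Bigr)\tr_PR_v+\frac{s^2}{d^2}\Ric(v,v)\Bigr]ds. \]
The integrand is non-negative since $j\ge k$. This proves \eqref{eq:laplace}.

We finish with a local estimate of Heintze--Karcher type \cite{HK}. Let $\zeta$ be a non-increasing Lipschitz function, equal to $1$ on $[0,2r]$ and to $0$ on $[3r,\infty)$. Define
\[ I(t)=\int_M\zeta(d_x+d_S)\,(1-d_S/t)_+\,d\vol. \]
We test \eqref{eq:laplace} against this integrand. Since $\an{\nabla d_x+\nabla d_S,\nabla u}\ge0$ almost everywhere, we obtain $tI'(t)\le(n-j+t/r)I(t)$. Hence for $t<2r$,
\[ \tfrac12\vol B(x,r)\le I(2r)\le e^2(2r/t)^{n-j}I(t). \]
For small $t$, \eqref{eq:density} shows that a maximal $t$-separated subset of $S\cap B(x,3r)$ has at most $C(n)t^{-j}\mu(B(x,4r))$ points. So $I(t)\le C(n)t^{n-j}\mu(B(x,4r))$. Together with the Bishop--Gromov inequality, this yields
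\[ \mu(B(x,4r))\ge c(n)r^{j-n}\vol B(x,r)\ge c(n)r^j\lambda^{-n}\vol B(x,\lambda). \]
Finally $e^\phi\ge(2\chi(x))^{-j}$ on $B(x,4r)\subset B(x,\lambda)$, and (3) follows.
\end{proof}

\section{Properness and its consequences}\label{sec:proofs}

We first prove Theorems C and A$'$, and then deduce the results on positive curvature.

\subsection{The Busemann function}

We always have $b\le\rho$. Suppose that $b/\rho$ does not tend to $1$. Then there are $\delta\in(0,\frac12]$ and points $z_m\to\infty$ with $b(z_m)\le(1-2\delta)\rho(z_m)$. By the definition of $b$, we have $\liminf_{q\to\infty}h_q(x)\ge-b(x)$ for each $x$. So for each $m$,
\begin{equation}\label{eq:hidden}
h_q(z_m)\ge-(1-\delta)\rho(z_m)\qquad\text{whenever $\rho(q)$ is large enough.}
\end{equation}
Let $\theta=\theta(n,\delta)$ be given by Proposition \ref{prop:angle}.

\begin{proof}[Proof of Theorem C]
Some fixed ball $B_r$ contains a $0$-stationary set. Suppose that \eqref{eq:hidden} holds, and put $s=10r/\theta$. After passing to a subsequence, $\rho(z_m)\ge2s$ for all $m$, and Proposition \ref{prop:angle} applies with $z=z_m$ and $q=z_{m'}$ for all $m<m'$. Hence $\sigma_s(z_m,z_{m'})\ge\theta/2$, contrary to Lemma \ref{lem:packing}. Thus $b/\rho\to1$.

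Consider a segment from $o$ to a point $z$, followed by a ray from $z$ along which $b$ increases at unit rate. Since $b\le\rho$ and $b/\rho\to1$, such curves converge to rays in any asymptotic cone of $M$. So every point of an asymptotic cone lies on a ray from the base point. By Sormani's pole group theorem \cite{So}, an open manifold with $\Ric\ge0$, all of whose asymptotic cones have this property, has finitely generated fundamental group.
\end{proof}

\begin{proof}[Proof of Theorem A$\,'$]
By the last paragraph it is enough to show that \eqref{eq:hidden} is impossible. Say that an integer $N$ is \emph{attained} if there are $t_i\to\infty$ and points $q_i^1,\dots,q_i^N$ such that
\[ \rho(q_i^a)/t_i\to\infty\quad\text{for all }a,\qquad \liminf_{i\to\infty}\sigma_{t_i}(q_i^a,q_i^{a'})\ge\theta\quad\text{for }a\ne a'. \]
Clearly $1$ is attained. We show that if $N$ is attained then so is $N+1$, which contradicts Lemma \ref{lem:packing}.

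Put $\beta_i=\min_ah_{q_i^a}$. Let $r_i$ be the largest $r\le t_i$ for which $\max_{\partial B_r}\beta_i\ge-(1-\delta)r$. By \eqref{eq:hidden}, $r_i\to\infty$. Choose $q_i^{N+1}\in\partial B_{r_i}$ with $\beta_i(q_i^{N+1})\ge-(1-\delta)r_i$. Pass to a subsequence along which $t_i/r_i$ converges in $[1,\infty]$. We claim that for each fixed $\tau\in(0,\frac12]$,
\begin{equation}\label{eq:claim}
\liminf_{i\to\infty}\sigma_{\tau r_i}(q_i^a,q_i^{a'})\ge\theta\qquad\text{for }1\le a<a'\le N+1.
\end{equation}

Suppose first that $a'=N+1$. By Proposition \ref{prop:existence}(2), for any small $\eps'>0$ and all large $i$ we may apply Proposition \ref{prop:angle} with $t=r_i$ and $r=\eps'r_i$. The separation in \eqref{eq:claim} is then at least $\theta-5\eps'/\tau$, and we let $\eps'\to0$.

Now suppose that $a'\le N$, and fix $0<\kappa<\theta/3$. We first find $t_i'\in[r_i,t_i]$, with $t_i'/r_i$ bounded, such that for large $i$
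\[ \sigma_{t_i'}(q_i^a,q_i^{a'})\ge\theta-3\kappa. \]
If $t_i/r_i$ is bounded, take $t_i'=t_i$. Otherwise $t_i/r_i\to\infty$. For large $i$ the maximality of $r_i$ gives $\beta_i\le-r_i$ on $\partial B_{2r_i}$, and $B_{r_i/2}$ is obstructed since $r_i\to\infty$. So Proposition \ref{prop:persist}(2) applies with $t=t_i$, $r=2r_i$ and $\sigma=\theta-\kappa$. It shows that we may take $t_i'=20r_i/\kappa$.

By Proposition \ref{prop:existence}(2), for any small $\eps'>0$ and all large $i$ we may now apply Proposition \ref{prop:persist}(1) with $t=t_i'$ and $r=\eps't_i'$. This gives
\[ \sigma_{\tau r_i}(q_i^a,q_i^{a'})\ge\theta-4\kappa-\frac{10\eps't_i'}{\tau r_i}. \]
Letting $i\to\infty$, then $\eps'\to0$, and then $\kappa\to0$ proves \eqref{eq:claim}.

If $\tau_i\to0$ slowly enough, then $\tau_ir_i\to\infty$ and \eqref{eq:claim} holds with $\tau_i$ in place of $\tau$. Moreover $\rho(q_i^a)/(\tau_ir_i)\to\infty$ for all $a\le N+1$. So $N+1$ is attained.
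\end{proof}

\subsection{Positive curvature}

\begin{proof}[Proof of Theorems A and D]
Suppose that $M$ contains an obstructed set. If $M$ is non-collapsed, then $b$ is proper by Theorem A$'$. If $k=n-2$, then $\vol B_R=O(R^2)$ by Proposition \ref{prop:existence}(1), and $b$ is proper by Theorem \ref{thm:CM}(1). Either conclusion contradicts Corollary \ref{cor:Shen}. The statements on homology follow because every cycle lies in a $(k-1)$-handlebody, which has the homotopy type of a complex of dimension less than $k$.
\end{proof}

\begin{proof}[Proof of Theorem B]
For $n=3$ this is contained in \cite{SY}, so let $n\ge4$. Every connected cover of $M$ is open and non-collapsed, and has $\Ric_2>0$. Thus Theorem A applies to all these covers. By Theorem \ref{thm:CM}(2), the universal cover is diffeomorphic to $\R^n$.

It follows that $M$ is aspherical and $\pi_1(M)$ is torsion-free. There is no subgroup $\Z^2$, since the corresponding cover would have non-zero $H_2$. Finitely generated subgroups of $\pi_1(M)$ are virtually nilpotent, by the theorems of Milnor \cite{Mi} and Gromov \cite{Gr2}. Having no torsion and no $\Z^2$, they are cyclic. A torsion-free locally cyclic group embeds in $\Q$.
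\end{proof}

\begin{Remark}
Non-collapsing enters only through Proposition \ref{prop:existence}(2). Without it, obstructed sets might lose a definite fraction of their volume at each of infinitely many scales by moving outwards. Our argument does not exclude this, and it is the reason why the collapsed case remains open for $2\le k\le n-3$.
\end{Remark}

\end{document}
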